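\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[breaklinks,colorlinks]{hyperref}

\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\newcommand{\wone}[1]{\left\|#1\right\|_{L_1\to L_{1,\infty}}}
\newcommand{\wpp}[1]{\left\|#1\right\|_{L_p\to L_{p,\infty}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Sharp localization of maximal inequalities]{Sharp localization of maximal inequalities\\ and the Stein--Str\"omberg bound in normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

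\begin{abstract}
Let $M_R$ be the Hardy--Littlewood maximal operator, with radii in $R\subseteq(0,\infty)$, on a metric measure space in which enlarging a radius by the factor $1+\frac1n$ multiplies the measure of a ball by at most $K$. We prove that for every $p\ge1$,
$$
\wpp{M_R}\le 2K^{1/p}+4\sup_{r>0}\wpp{M_{R\cap[r,nr]}}.
$$
This is the optimal form of the localization theorem of Naor and Tao. We then show that its two main consequences cannot be substantially improved even in normed spaces. There is a norm on $\R^n$ whose maximal operator has weak $(1,1)$ norm $\gtrsim n/((\log n)^2\log\log n)$, so the $O(n\log n)$ bound of Stein and Str\"omberg is optimal up to logarithmic factors. There is also a norm for which the lacunary maximal operator has weak $(1,1)$ norm $\gtrsim\log n$, which is optimal up to a constant factor. For the cube we obtain the lower bound $\sqrt n$. The best previous lower bound for any norm was $n^{1/4}$.
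\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Throughout, a \emph{metric measure space} $(X,d,\mu)$ consists of a separable metric space and a Radon measure that gives positive and finite mass to every closed ball $B(x,r)$ with $r>0$. For a set of radii $R\subseteq(0,\infty)$ put
$$
A_rf(x)\eqdef\frac1{\mu(B(x,r))}\int_{B(x,r)}|f|\,d\mu,\qquad M_Rf\eqdef\sup_{r\in R}A_rf,
$$
with $M_\emptyset=0$. The \emph{Hardy--Littlewood maximal operator} is $M=M_{(0,\infty)}$, and the \emph{lacunary maximal operator} is $M_{2^\Z}$. For $1\le p<\infty$, the \emph{weak $(p,p)$ norm} $\wpp{M_R}$ is the smallest $C\in[0,\infty]$ such that $\mu(M_Rf>\lambda)\le C^p\lambda^{-p}\|f\|_{L_p}^p$ for all $f\in L_p(X)$ and $\lambda>0$. We write $a\lesssim b$ or $a=O(b)$ if $|a|\le Cb$ for a universal constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Subscripts indicate parameters on which $C$ may depend.

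When $X$ is an $n$-dimensional normed space with Lebesgue measure, it is known that
\begin{equation}\label{eq:SS}
\wone{M}\lesssim n\log n\qquad\text{and}\qquad\wone{M_{2^\Z}}\lesssim\log n.
\end{equation}
The first estimate is due to Stein and Str\"omberg~\cite{SS}, and the second to Men\'arguez and Soria~\cite{MS}. Neither has been improved for general norms. For the Euclidean norm much more is true: the bound $O(n)$ of~\cite{SS} was lowered to $O(\sqrt n\log n)$ by Spector and Stockdale~\cite{SpSt}, and a recent preprint of Wang, Yu, Zhang, Zhang and Zhao~\cite{WYZZZ} obtains $O(\log\log n)$. Also, for $p>\frac32$ the norm of $M$ on $L_p$ is bounded independently of the dimension and of the norm, by theorems of Bourgain~\cite{Bou} and Carbery~\cite{Car}. We refer to~\cite{DGM} for a survey.

Lower bounds that grow with the dimension have come from the cube, that is, from $X=\ell_\infty^n$. Aldaz~\cite{Ald} proved that in this case $\wone{M}\to\infty$, Aubrun~\cite{Aub} obtained the rate $(\log n)^{1-o(1)}$, and Iakovlev and Str\"omberg~\cite{IS} obtained $n^{1/4}$. To our knowledge no larger lower bound has been proved for any norm.

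Naor and Tao~\cite{NT} derived both estimates in~\eqref{eq:SS} from a localization theorem for metric measure spaces, and so extended them to Ahlfors--David $n$-regular spaces. They also showed that both are attained in that larger class, by an Abelian group built from finite fields. This leaves two questions. What is the optimal form of the localization theorem? Is the extremal behavior special to such groups, or does it occur in normed spaces? We answer the first question completely. We answer the second completely for $M_{2^\Z}$, and up to logarithmic factors for $M$.

\subsection{The sharp localization theorem}

Following~\cite{NT}, the space $(X,d,\mu)$ is called \emph{$n$-microdoubling with constant $K$} if
\begin{equation}\label{eq:micro}
\mu\left(B\left(x,\left(1+\tfrac1n\right)r\right)\right)\le K\mu(B(x,r))
\end{equation}
for all $x\in X$ and $r>0$. An $n$-dimensional normed space has this property with $K=e$. Given $R$, $n$ and $p$, write
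$$
Q\eqdef\sup_{r>0}\wpp{M_{R\cap[r,nr]}}.
$$
The main theorem of~\cite{NT} states that if~\eqref{eq:micro} holds with $K\ge5$, then
\begin{equation}\label{eq:NT}
\wpp{M_R}\lesssim K+\left(1+\frac{\log\log K}{1+\log n}\right)^{1/p}Q.
\end{equation}
Its proof uses random partitions and martingales. Criado and Soria~\cite{CS} later gave a deterministic proof of an inequality of this type, with constants depending on $K$, and Aldaz~\cite{Ald2} obtained the $n\log n$ bound in metric spaces by a covering argument. We make the coefficient of $Q$ universal and replace $K$ by $K^{1/p}$.

\begin{theorem}[Sharp localization]\label{thm:local}
Let $n,K,p\ge1$ and $\emptyset\ne R\subseteq(0,\infty)$. Suppose that the metric measure space $(X,d,\mu)$ satisfies~\eqref{eq:micro} for all $x\in X$ and all $r\in R$. Then
$$
\wpp{M_R}\le2\left(K+2Q^p\right)^{1/p}\le2K^{1/p}+4Q.
$$
\end{theorem}

Neither term can be reduced by more than a constant factor. The inequality $\wpp{M_R}\ge Q$ is obvious, and the other term is accounted for by the following example.

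\begin{proposition}\label{prop:star}
For all $n,p\ge1$ and $K\ge2$ there are an $n$-microdoubling space with constant $K$ and a set of radii $R$ for which $Q\le\frac32$ and $\wpp{M_R}\ge\frac14K^{1/p}$.
\end{proposition}

\subsection{Lower bounds in normed spaces}

A \emph{body} will mean a compact convex set $B\subseteq\R^n$ with nonempty interior and $B=-B$. We denote by $M^B_R$ the maximal operator for Lebesgue measure and the norm whose unit ball is $B$.

Each $A_r$ is then a contraction of $L_1$, and $A_s\le eA_r$ when $r/(1+\frac1n)\le s\le r$. Hence
\begin{equation}\label{eq:trivial}
\wone{M^B_{[1,2]}}\lesssim n.
\end{equation}
Since $[r,nr]$ is covered by $O(\log n)$ intervals of the form $[s,2s]$, Theorem~\ref{thm:local} yields~\eqref{eq:SS}. Thus the bound $n\log n$ is the product of a factor $n$, which comes from a single dyadic range of radii, and a factor $\log n$, which counts the dyadic ranges that can interact. We show that the first factor is nearly attained in normed spaces and that the second is attained.

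\begin{theorem}[Almost linear example]\label{thm:linear}
For every $n\ge3$ there is a body $B\subseteq\R^n$, invariant under changes of sign of the coordinates, such that
$$
\wone{M^B}\ge\wone{M^B_{[1,2]}}\gtrsim\frac{n}{(\log n)^2\log\log n}.
$$
\end{theorem}

Together with~\eqref{eq:SS}, this gives $\sup_{B\subseteq\R^n}\wone{M^B}=n^{1+o(1)}$. In particular the Euclidean estimates of~\cite{SpSt,WYZZZ} do not extend to general norms.

\begin{theorem}[Lacunary example]\label{thm:lacunary}
For every $n\ge2$ there is a body $B\subseteq\R^n$ such that
$$
\wone{M^B_{2^\Z}}\gtrsim\log n.
$$
\end{theorem}

So the bound of Men\'arguez and Soria is optimal. Moreover, the weak $(1,1)$ norm of $M^B_{2^\Z\cap[r,Lr]}$ is at most $1+\log_2L$. Therefore the windows $[r,nr]$ in Theorem~\ref{thm:local} cannot be replaced by $[r,n^{o(1)}r]$, even if one considers only normed spaces.

The method also doubles the exponent of Iakovlev and Str\"omberg.

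\begin{theorem}[The cube]\label{thm:cube}
For $B=[-1,1]^n$ we have $\wone{M^B_{[1,2]}}\gtrsim\sqrt n$.
\end{theorem}

\begin{remark}
We do not determine the exact order of $\sup_B\wone{M^B}$. A factor $(\log n)^3\log\log n$ separates Theorem~\ref{thm:linear} from~\eqref{eq:SS}, and a factor $(\log n)^2\log\log n$ separates it from~\eqref{eq:trivial}. The examples in Theorems~\ref{thm:linear} and~\ref{thm:lacunary} are different bodies, and we do not know how to multiply their gains. We also do not know whether $\sqrt n$ is the correct order for the cube.
\end{remark}

\subsection{Overview of the proofs}

Theorem~\ref{thm:local} is proved in Section~\ref{sec:local} by a greedy selection of balls, from large radii to small. Applying the local operators to the restrictions of $f$ to essentially disjoint sets is an idea from~\cite{NT,CS}. Discarding the part of $f$ that lies in the balls already chosen is a feature of Lindenstrauss' covering argument~\cite{Lin}. Our selection rule tests each ball against the part of $f^p$ that has not yet been discarded, so that no control of overlaps is needed.

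The lower bounds share the aim of the example in~\cite{NT}: we look for a measure whose averages at many different radii live on disjoint sets and have the \emph{same height}. As in~\cite{Ald,Aub,IS}, we start from a lattice. For suitable bodies the typical logarithmic height of the lattice averages is an \emph{increasing} concave function of $\log r$ on some interval. In Section~\ref{sec:level} we cancel this function exactly, up to a bounded error, by adjoining about $\sqrt n$ independent Poisson processes in new coordinates. The result is the lower bound $n/T$, where $T$ is the size of the random fluctuations of the logarithmic height.

For the cube $T=\sqrt n$, as the central limit theorem dictates. To prove Theorem~\ref{thm:linear} we build the suppression of these fluctuations into the body. They are governed by a one-parameter family of sums $\sum_j\psi_t(z_j)$. A uniformly convex function stays convex when a small multiple of such a sum is added to it, so there is a convex body on most of which all these sums are nearly constant. Because the functions $\psi_t$ are analytic, the cost is only polylogarithmic. Theorem~\ref{thm:lacunary} uses the same device with a single oscillating sum.

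\section{Localization by greedy selection}\label{sec:local}

In this section a ball is understood to come with a specified center and radius.

\begin{lemma}\label{lem:greedy}
Let $0\le F\in L_1(X)$, let $U\subseteq X$ be measurable, and let $\mathscr B$ be a family of balls. There is a finite (possibly empty) or infinite sequence $B_1,B_2,\ldots\in\mathscr B$ such that $U'=U\cup\bigcup_iB_i$ satisfies
$$
\sum_i\mu(B_i)\le\int_{U'\setminus U}F\,d\mu\qquad\text{and}\qquad\int_{B\setminus U'}F\,d\mu\le\mu(B)\quad\text{for all }B\in\mathscr B.
$$
\end{lemma}

\begin{proof}
Suppose that $B_1,\ldots,B_{i-1}$ have been chosen. Let $w_i(B)$ be the integral of $F$ over $B\setminus(U\cup B_1\cup\dots\cup B_{i-1})$, and call $B\in\mathscr B$ \emph{heavy} if $w_i(B)>\mu(B)$. If no ball is heavy, stop. Otherwise choose a heavy ball $B_i$ for which $w_i(B_i)$ is at least half of the supremum of $w_i$ over the heavy balls. Then
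$$
\sum_i\mu(B_i)\le\sum_iw_i(B_i)=\int_{U'\setminus U}F\,d\mu<\infty.
$$
A ball $B$ that violates the second assertion is heavy at every stage. The process then never stops, and $w_i(B_i)\ge\frac12\mu(B)>0$ for all $i$, which contradicts the convergence of the series.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Fix $0\le f\in L_p(X)$. By homogeneity we have to prove that
\begin{equation}\label{eq:goal}
\mu(M_Rf>2)\le(K+2Q^p)\|f\|_{L_p}^p.
\end{equation}
The function $r\mapsto A_rf(x)$ is right continuous, and $R$ has a countable subset whose nonincreasing sequences converge to all the points of $R$. By monotone convergence we may therefore assume that $R$ is finite.

Partition $R$ into blocks $R_1,\ldots,R_m$ as follows: $\rho_k$ is the largest radius that is not in $R_1\cup\dots\cup R_{k-1}$, and $R_k=R\cap[\rho_k/n,\rho_k]$. Then $\rho_{k+1}<\rho_k/n$, and consequently
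\begin{equation}\label{eq:separated}
r\in R_k,\quad r'\in R_l,\quad l\le k-2\quad\implies\quad r\le r'/n.
\end{equation}
Put $U_{-1}=U_0=\emptyset$. For $k=1,\ldots,m$, apply Lemma~\ref{lem:greedy} to $F=f^p$, $U=U_{k-1}$ and the family of all balls with radius in $R_k$, and call the resulting set $U_k$. By Jensen's inequality,
\begin{equation}\label{eq:residual}
M_{R_k}\left(f\1_{X\setminus U_k}\right)\le1\quad\text{everywhere}.
\end{equation}
Let $\Omega$ be the union of the balls $B(x',(1+\frac1n)r')$, where $B(x',r')$ ranges over the balls selected at all stages. By~\eqref{eq:micro} and Lemma~\ref{lem:greedy},
$$
\mu(\Omega)\le K\sum_{k=1}^m\int_{U_k\setminus U_{k-1}}f^p\,d\mu\le K\|f\|_{L_p}^p.
$$

Let $x\notin\Omega$ and $r\in R_k$. If $B(x,r)$ met a ball $B(x',r')$ selected at a stage $l\le k-2$, then~\eqref{eq:separated} would give $d(x,x')\le(1+\frac1n)r'$, so that $x\in\Omega$. Hence $B(x,r)$ is disjoint from $U_{k-2}$, and~\eqref{eq:residual} shows that
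$$
A_rf(x)\le1+M_{R_k}\left(f\1_{U_k\setminus U_{k-2}}\right)(x).
$$
Each point lies in at most two of the sets $U_k\setminus U_{k-2}$. Therefore
$$
\mu\left(\{M_Rf>2\}\setminus\Omega\right)\le\sum_{k=1}^m\mu\left(M_{R_k}\left(f\1_{U_k\setminus U_{k-2}}\right)>1\right)\le2Q^p\|f\|_{L_p}^p,
$$
and~\eqref{eq:goal} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:star}]
We use a version of the star example of~\cite{NT} with edges of very different lengths. Let $m=\lfloor K\rfloor-1$, $r_j=(2n)^j$ and $R=\{r_1,\ldots,r_m\}$. Give $X=\{x_0,\ldots,x_m\}$ the counting measure and the metric defined by $d(x_0,x_j)=r_j$ and $d(x_i,x_j)=r_i+r_j$ for distinct $i,j\ge1$. Since $\mu(X)\le K$, condition~\eqref{eq:micro} holds.

The ball $B(x_i,r_j)$ equals $\{x_0,\ldots,x_j\}$ if $i=0$, equals $\{x_0,\ldots,x_{j-1}\}$ if $0<i<j$, equals $\{x_0,x_j\}$ if $i=j$, and equals $\{x_i\}$ if $i>j$. So $A_{r_j}$ has norm at most $\frac1{j+1}+\frac{j-1}j+\frac12\le\frac32$ on $L_1$, and hence on $L_p$. An interval $[r,nr]$ contains at most one point of $R$, so $Q\le\frac32$. On the other hand $M_R\1_{\{x_0\}}\ge\frac12$ everywhere, whence $\wpp{M_R}\ge\frac12(m+1)^{1/p}\ge\frac14K^{1/p}$.
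\end{proof}

\section{Stationary measures}\label{sec:level}

We write $|E|$ for the Lebesgue measure of $E$. Testing on $f\otimes\1_{[-L,L]}$ and letting $L\to\infty$ shows that, for bounded $R$,
\begin{equation}\label{eq:pad}
\wone{M_R^{B\times[-1,1]}}\ge\wone{M_R^B}.
\end{equation}
Thus we can always increase the dimension of an example. All of these norms are at least $1$, so in Theorems~\ref{thm:linear}--\ref{thm:cube} only large $n$ need be considered.

\subsection{Transference}

An \emph{environment} on $\R^n$ is a random nonnegative Radon measure $\nu$ whose law is translation invariant and which satisfies $\E[\nu(E)]=|E|$ for all Borel sets $E$. Given a body $B$ and an environment $\nu$, we define
$$
D_r\eqdef\frac{\nu(rB)}{|rB|}\qquad\text{and}\qquad\PP_r(G)\eqdef\E\left[D_r\1_G\right].
$$
Since $\E[D_r]=1$, the \emph{size-biased law} $\PP_r$ is a probability measure. We denote the corresponding expectation by $\E_r$.

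If we take a product of bodies and the product of independent environments, then $D_r$ is the product of the corresponding variables of the factors. Under $\PP_r$ the factors remain independent, and each has its own size-biased law.

The next lemma is a form of the standard passage from functions to measures; compare~\cite{Ald,DGM}.

\begin{lemma}\label{lem:transfer}
For every finite set of radii $R$ and every $\lambda>0$,
$$
\wone{M_R^B}\ge\lambda\,\PP\left(\max_{r\in R}D_r>\lambda\right).
$$
\end{lemma}

\begin{proof}
Let $\tau$ be a finite nonnegative measure and $(\phi_k)$ a nonnegative approximate identity. Then $\tau*\phi_k*\1_{rB}\to\tau*\1_{rB}$ in $L_1$ for each $r\in R$. Passing to an almost everywhere convergent subsequence and using Fatou's lemma, we get
$$
\lambda\left|\left\{x:\ \max_{r\in R}\frac{\tau(x+rB)}{|rB|}>\lambda\right\}\right|\le\wone{M_R^B}\tau(\R^n).
$$
Apply this to the restriction of $\nu$ to $(L+\max R)B$, keep only the points $x\in LB$, and take expectations. By stationarity the left side becomes $\lambda|LB|\,\PP(\max_{r\in R}D_r>\lambda)$. Now divide by $|LB|$ and let $L\to\infty$.
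\end{proof}

\subsection{Leveling by Poisson processes}

The following proposition is the common source of Theorems~\ref{thm:linear} and~\ref{thm:cube}.

\begin{proposition}\label{prop:level}
Fix $c\in(0,1)$ and an interval $J=[a,b]$ with $0<b-a\le\log2$, and let $n$ be sufficiently large in terms of $c$ and $J$. Suppose that $g\in C^2(J)$ satisfies
\begin{equation}\label{eq:g}
cn\le g'(t)\le n/c\qquad\text{and}\qquad cn\le-g''(t)\le n/c\qquad(t\in J).
\end{equation}
Let $T\ge1$, and let a body $B\subseteq\R^n$ and an environment $\nu$ satisfy
\begin{equation}\label{eq:concentration}
\PP_{e^t}\left(\left|\log D_{e^t}-g(t)\right|\le T\right)\ge\tfrac12\qquad(t\in J).
\end{equation}
Then there is an integer $N\le n/c+1$ such that $\overline B=B\times[-1,1]^N$ satisfies
$$
\wone{M^{\overline B}_{[1,2]}}\gtrsim_{c,J}\frac nT.
$$
\end{proposition}

\begin{proof}
In this proof all implied constants may depend on $c$ and $J$.

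We begin by approximating $-g$ by a piecewise linear function with integer slopes. Put $L=\lceil\sqrt n\rceil$, $\Delta=(b-a)/L$ and $\tau_k=a+k\Delta$. For $1\le k\le L$ let $m_k$ be the slope of the chord of $g$ over $[\tau_{k-1},\tau_k]$, rounded up to an integer. Set $m_{L+1}=0$ and $n_k=m_k-m_{k+1}$. By~\eqref{eq:g},
$$
n_k\ge cn\Delta-1\gtrsim\sqrt n\quad(k<L),\qquad n_L\ge cn,\qquad N\eqdef\sum_{k=1}^Ln_k=m_1\le n/c+1.
$$
The function $\ell(t)=\sum_{k=1}^Ln_k(\tau_k-t)_+$ vanishes at $b$ and has slope $-m_k$ on $(\tau_{k-1},\tau_k)$. Linear interpolation changes $g$ by at most $\Delta^2n/(8c)$, and rounding the slopes changes it by at most $b-a$. Hence
\begin{equation}\label{eq:cancel}
|g(t)+\ell(t)-g(b)|\lesssim1\qquad(t\in J).
\end{equation}

Next we realize $\ell$ by an environment. Let $\Pi_1,\ldots,\Pi_L$ be Poisson point processes, independent of each other and of $\nu$, where $\Pi_k$ lives on $\R^{n_k}$ and has intensity $(2e^{\tau_k})^{-n_k}$. The counting measure of $\Pi_k$, divided by this intensity, is an environment, and we pair it with the body $[-1,1]^{n_k}$. Let $N_k(t)$ be the number of points of $\Pi_k$ in $[-e^t,e^t]^{n_k}$. It is a Poisson variable with mean $\kappa_k(t)=e^{n_k(t-\tau_k)}$, and the $k$th factor has density ratio $D^{(k)}_{e^t}=N_k(t)/\kappa_k(t)$. We claim that
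\begin{equation}\label{eq:block}
\E_{e^t}\left|\log D^{(k)}_{e^t}-n_k(\tau_k-t)_+\right|\le2e^{-n_k|t-\tau_k|/2}.
\end{equation}
If $t\le\tau_k$, the quantity inside the absolute value is $\log N_k(t)$. Under $\PP_{e^t}$ the variable $N_k(t)-1$ is Poisson with mean $\kappa_k(t)\le1$, so the left side of~\eqref{eq:block} is at most $\kappa_k(t)$. If $t>\tau_k$, then the inequality $x|\log x|\le|x-1|+(x-1)^2$ bounds it by $\kappa_k(t)^{-1/2}+\kappa_k(t)^{-1}$. This proves~\eqref{eq:block}.

Since $n_k\Delta\gtrsim1$ for all $k$, summing~\eqref{eq:block} over $k$ gives a convergent geometric series. By Markov's inequality there is $C\lesssim1$ such that
\begin{equation}\label{eq:poisson}
\PP_{e^t}\left(\left|\sum_{k=1}^L\log D^{(k)}_{e^t}-\ell(t)\right|>C\right)\le\frac1{20}\qquad(t\in J).
\end{equation}

The last process also separates the radii. Let $t_i=a+i/n_L$ and $r_i=e^{t_i}$ for $0\le i\le I$, where $I=\lfloor n_L(b-a)\rfloor\gtrsim n$. The events
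$$
G_i\eqdef\left\{N_L(t_{i-1})=0<N_L(t_i)\right\}\qquad(1\le i\le I)
$$
are pairwise disjoint. As $\kappa_L\le1$ on $J$,
$$
\PP_{r_i}(G_i)=e^{-\kappa_L(t_{i-1})}\,\frac{\kappa_L(t_i)-\kappa_L(t_{i-1})}{\kappa_L(t_i)}\ge e^{-1}(1-e^{-1})>\frac15.
$$

Let $\overline D_r=D_r\prod_kD_r^{(k)}$ be the density ratio of $\overline B$ in the product environment. Under $\PP_{r_i}$, the event $G_i$ is independent of the event in~\eqref{eq:concentration}. Combining this with~\eqref{eq:cancel} and~\eqref{eq:poisson}, we find $C'\lesssim1$ such that
$$
\PP_{r_i}\left(G_i\cap\left\{\left|\log\overline D_{r_i}-g(b)\right|\le C'T\right\}\right)\ge\frac1{10}-\frac1{20}\qquad(1\le i\le I).
$$
By the pigeonhole principle there is $\lambda>0$ for which the events $G_i'=G_i\cap\{\lambda<\overline D_{r_i}\le e\lambda\}$ satisfy $\sum_i\PP_{r_i}(G_i')\gtrsim I/T$. These events are disjoint, so
$$
\lambda\,\PP\left(\max_i\overline D_{r_i}>\lambda\right)\ge\lambda\sum_{i=1}^I\PP(G_i')\ge\frac1e\sum_{i=1}^I\PP_{r_i}(G_i')\gtrsim\frac nT.
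$$
The radii $r_i$ lie in $[e^a,2e^a]$. Lemma~\ref{lem:transfer} and dilation invariance complete the proof.
\end{proof}

\section{Sharpness in normed spaces}

We now prove Theorems~\ref{thm:cube}, \ref{thm:linear} and~\ref{thm:lacunary}, in that order. We write $\T=\R/2\pi\Z$. Densities on $\T^n$ are taken with respect to the Haar probability measure, and $\widehat f(\xi)=\int_\R f(s)e^{-i\xi s}\,ds$.

\subsection{The cube}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Let $B=[-1,1]^n$, let $U$ be uniformly distributed on $B$, and let $\nu$ be $2^n$ times the counting measure of $U+2\Z^n$. For $1\le r<2$, the interval $[-r,r]$ contains two points of $U_j+2\Z$ with probability $r-1$, and one point otherwise. Thus $D_r=2^Sr^{-n}$, where $S$ is the number of indices $j$ of the first kind. Under $\PP_r$ the variable $S$ is binomial with parameters $n$ and $2(r-1)/r$. So under $\PP_{e^t}$ the variable $\log D_{e^t}$ has variance at most $n/4$ and mean
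$$
g(t)=n\left((1-e^{-t})\log4-t\right).
$$
We have $g'(t)=n(e^{-t}\log4-1)$ and $g''(t)=-ne^{-t}\log4$. Since $e^{1/4}<\log4$, condition~\eqref{eq:g} holds on $J=[0,\frac14]$ with a universal $c$. By Chebyshev's inequality,~\eqref{eq:concentration} holds with $T=\sqrt n$. Proposition~\ref{prop:level} gives the lower bound $\gtrsim\sqrt n$ for a cube of dimension $O(n)$, and~\eqref{eq:pad} finishes the proof.
\end{proof}

\subsection{A preliminary construction}

For an even probability density $\varrho$ in the Schwartz class of $\R$ and for $r>0$, let
\begin{equation}\label{eq:q}
q_r(\theta)\eqdef\frac{2\pi}r\sum_{k\in\Z}\varrho\left(\frac{\theta+2\pi k}r\right)=\sum_{k\in\Z}\widehat\varrho(kr)e^{ik\theta}.
\end{equation}
If $Z$ has density $\varrho$, then $q_r$ is the density of $rZ$ modulo $2\pi$. We need a uniformly log-concave $\varrho$ for which $q_r$ moves \emph{away} from the uniform density as $r$ increases through some interval. When $\varrho>0$, put
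$$
\psi_t(s)\eqdef\log q_{e^t}(e^ts),\qquad h(t)\eqdef\int_\R\psi_t(s)\varrho(s)\,ds=\int_\T q_{e^t}\log q_{e^t}.
$$

\begin{lemma}\label{lem:onedim}
There are an even Schwartz probability density $\varrho=e^{-v}$, a compact interval $J$ of length in $(0,\log2]$, and constants $\delta,C_0>0$ with the following properties.
\begin{enumerate}
\item For all $s\in\R$ we have $v''(s)\ge\frac12$ and $|v(s)-\cosh s|\le C_0$.
\item For $t\in J$ the function $\psi_t$ is even and extends holomorphically to a neighborhood of the strip $\{|\operatorname{Im}s|\le2\delta\}$, with $|\psi_t|\le C_0$ on this strip.
\item The function $\psi_t(s)$ is smooth in $(t,s)$, and $|\partial_t\psi_t(s)|+|\partial_t^2\psi_t(s)|\le C_0(1+s^2)$ on $J\times\R$.
\item We have $h'>0$ and $h''<0$ on $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a large number $\omega$ let
$$
\varrho(s)=c_\omega e^{-\cosh s}\left(1+\omega^{-3}\cos\omega s\right),
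$$
where $c_\omega\asymp1$ is the normalizing constant. Then $v''(s)=\cosh s+O(1/\omega)$, so (1) holds when $\omega$ is large.

Let $\phi$ be the Fourier transform of $e^{-\cosh s}$. Moving the contour of integration to the lines $\operatorname{Im}s=\pm1$, on which $\operatorname{Re}\cosh s=\cos1\cdot\cosh(\operatorname{Re}s)$, shows that $|\phi(\xi)|\lesssim e^{-|\xi|}$. We have
\begin{equation}\label{eq:rhohat}
\widehat\varrho(\xi)=c_\omega\left(\phi(\xi)+\frac{\phi(\xi-\omega)+\phi(\xi+\omega)}{2\omega^3}\right).
\end{equation}
Pinsker's inequality $\int q\log q\ge\frac12(\int|q-1|)^2$ and the inequality $x\log x\le x^2-x$ give
$$
\frac12\widehat\varrho(r)^2\le h(\log r)\le\sum_{k\ne0}\widehat\varrho(kr)^2.
$$
By~\eqref{eq:rhohat}, $\widehat\varrho(\omega)\asymp\omega^{-3}$ for large $\omega$, so $h(\log\omega)\gtrsim\omega^{-6}$. If $r=2\omega/3$ and $k\neq0$, then $kr$ and $kr\pm\omega$ are nonzero multiples of $\omega/3$, so $h(\log(2\omega/3))\lesssim e^{-2\omega/3}$. We fix $\omega$ so large that $h(\log(2\omega/3))<h(\log\omega)$.

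The function $q_r(\theta)$ is positive and smooth in $(r,\theta)$, so $h$ is smooth. By the previous paragraph $h'(t_1)>0$ for some $t_1$. Since $h\ge0$ and $h(t)\to0$ as $t\to\infty$, the derivative $h'$ has a first zero $t_2>t_1$. By the mean value theorem there is a point in $(t_1,t_2)$ at which $h''<0<h'$. A short interval $J$ around this point satisfies (4).

Assertion (3) follows from the chain rule, because the derivatives of $\log q_r(\theta)$ are bounded on the compact set $e^J\times\T$. Finally, $|\widehat\varrho(\xi)|\lesssim_\omega e^{-|\xi|}$. By~\eqref{eq:q} the functions $q_r$, $r\in e^J$, are therefore holomorphic on a fixed strip around the real axis, and they and their derivatives are uniformly bounded there. They are uniformly bounded below on $\R$, so their real parts are uniformly bounded below on a narrower strip. This gives (2).
\end{proof}

\subsection{The almost linear example}

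We fix $\varrho$, $v$, $J$, $\delta$ and $C_0$ as in Lemma~\ref{lem:onedim}; quantities that depend only on them are universal constants. For $z\in\R^n$ and $t\in J$ define
$$
V(z)\eqdef\sum_{j=1}^nv(z_j),\qquad F_t(z)\eqdef\sum_{j=1}^n\psi_t(z_j),\qquad T_n\eqdef(\log n)^2\log\log n.
$$
Thus $e^{-V}$ is a probability density on $\R^n$. The next lemma provides a fairly large set on which all the functions $F_t$ are nearly constant.

\begin{lemma}\label{lem:rigid}
For all sufficiently large $n$ there are a Borel set $\Sigma\subseteq\R^n$, a number $V_0$, and a function $g\in C^2(J)$ satisfying~\eqref{eq:g} with a universal constant $c$, such that $\int_\Sigma e^{-V}\ge e^{-O(T_n)}$ and
$$
|V(z)-V_0|\le1,\qquad\max_{t\in J}|F_t(z)-g(t)|\le1\qquad(z\in\Sigma).
$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:linear} assuming Lemma~\ref{lem:rigid}]
By Lemma~\ref{lem:onedim}(2) and Cauchy's estimates there is a constant $\e\in(0,1]$ such that $\e|\psi_t''|\le\frac12$ on $\R$ for all $t\in J$. Define
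\begin{equation}\label{eq:body}
B\eqdef\left\{z\in\R^n:\ V(z)+\e\max_{t\in J}|F_t(z)-g(t)|\le V_0+2\right\}.
\end{equation}
The left side of the inequality in~\eqref{eq:body} is the maximum, over $t$ and the choice of sign, of
$$
\sum_{j=1}^n(v\pm\e\psi_t)(z_j)\mp\e g(t).
$$
Each of these functions is convex, and even in every coordinate. The set $B$ is bounded and contains $\Sigma$. So $B$ is a body, and it is invariant under changes of sign.

Put $\Gamma=e^{V_0+2}/|B|$. Since $e^{-V}$ is a probability density, $|\{V\le u\}|\le e^u$ for every $u$, and in particular $\Gamma\ge1$. Since $|B|\ge|\Sigma|\ge e^{V_0-1}\int_\Sigma e^{-V}$, we also have
\begin{equation}\label{eq:Gamma}
\log\Gamma\lesssim T_n.
\end{equation}
Let $Y$ be uniformly distributed on $B$. Then
$$
\PP\left(V(Y)\le V_0+2-(\log\Gamma+3)\right)\le\frac{e^{V_0+2}e^{-3}}{\Gamma|B|}=e^{-3}.
$$
In view of~\eqref{eq:body}, this implies that
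\begin{equation}\label{eq:Frigid}
\PP\left(\max_{t\in J}|F_t(Y)-g(t)|>\frac{\log\Gamma+3}\e\right)\le e^{-3}.
\end{equation}

Let $\Theta$ be uniformly distributed on $\T^n$, and let $\nu$ be $(2\pi)^n$ times the counting measure of $\Theta+2\pi\Z^n$. Fix $t\in J$ and put $r=e^t$. Then
$$
D_r=\frac{(2\pi)^n}{r^n|B|}\sum_{k\in\Z^n}\1_B\left(\frac{\Theta+2\pi k}r\right),
$$
which is the density of $rY$ modulo $2\pi$, evaluated at $\Theta$. Hence under $\PP_r$ the variable $\Theta$ has the law of $rY$ modulo $2\pi$.

We compare $D_r$ with $W\eqdef\prod_{j=1}^nq_r(\Theta_j)$. By the definition of $\psi_t$, the law of $\log W$ under $\PP_r$ is that of $F_t(Y)$. The pointwise inequality $\1_B/|B|\le\Gamma e^{-V}$ and~\eqref{eq:q} give $D_r\le\Gamma W$. In the other direction,
$$
\PP_r\left(D_r<e^{-3}W\right)=\E\left[D_r\1_{\{D_r<e^{-3}W\}}\right]\le e^{-3}\,\E[W]=e^{-3}.
$$
Together with~\eqref{eq:Frigid}, these two facts yield
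$$
\PP_r\left(|\log D_r-g(t)|\le\left(1+\frac1\e\right)(\log\Gamma+3)\right)\ge1-2e^{-3}>\frac12.
$$
By~\eqref{eq:Gamma}, the hypotheses of Proposition~\ref{prop:level} hold with $T\lesssim T_n$. We obtain a body $B\times[-1,1]^N$ of dimension $O(n)$ for which the weak $(1,1)$ norm of $M_{[1,2]}$ is $\gtrsim n/T_n$. The theorem follows from~\eqref{eq:pad}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
Let $Z$ have density $e^{-V}$, so that its coordinates are independent with density $\varrho$, and put $A=2\log\log n$. As $\cosh A\ge\frac12(\log n)^2$, Lemma~\ref{lem:onedim}(1) shows that $Z\in[-A,A]^n$ with probability tending to $1$. For $i=1,2$, the random function $t\mapsto\partial_t^i\psi_t(Z_1)$ is continuous on $J$, has an integrable supremum by Lemma~\ref{lem:onedim}(3), and has mean $h^{(i)}$. By the uniform law of large numbers,
$$
\max_{t\in J}\left|\tfrac1n\partial_t^iF_t(Z)-h^{(i)}(t)\right|\to0\quad\text{in probability}.
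$$
Let $\mathscr G$ be the set of $z\in[-A,A]^n$ for which $t\mapsto F_t(z)$ satisfies~\eqref{eq:g}. By Lemma~\ref{lem:onedim}(4), if $c$ is a small enough constant and $n$ is large, then $\PP(Z\in\mathscr G)\ge\frac12$. Also $|V|\le n(\cosh A+C_0)\le n^2$ on $\mathscr G$.

Partition $[-A,A]$ into $O(A)$ intervals $I$ of length at most $\delta$, with midpoints $s_I$. By Lemma~\ref{lem:onedim}(2), for $s\in I$ and $t\in J$,
$$
\psi_t(s)=\sum_{k=0}^\infty a_{I,k}(t)\left(\frac{s-s_I}\delta\right)^k,\qquad|a_{I,k}(t)|\le C_02^{-k}.
$$
Let $k_0=\lceil3\log n\rceil$, so that $2^{-k_0}\le n^{-2}$, and define
$$
S_{I,k}(z)\eqdef\sum_{j:\ z_j\in I}\left(\frac{z_j-s_I}\delta\right)^k\in[-n,n].
$$
Then for $z\in\mathscr G$ and $t\in J$,
\begin{equation}\label{eq:taylor}
F_t(z)=\sum_I\sum_{k=0}^{k_0}a_{I,k}(t)S_{I,k}(z)+O\left(\frac1n\right).
\end{equation}

Divide $\mathscr G$ into classes according to the values of $\lfloor V(z)\rfloor$ and of all the integers $\lfloor nS_{I,k}(z)\rfloor$ with $k\le k_0$. There are at most $(3n^2)^{O(Ak_0)}=e^{O(T_n)}$ classes, so one class $\Sigma$ satisfies $\PP(Z\in\Sigma)\ge e^{-O(T_n)}$. If $z,z'\in\Sigma$, then $|V(z)-V(z')|\le1$, and~\eqref{eq:taylor} gives $|F_t(z)-F_t(z')|\lesssim A/n$ for all $t\in J$. For large $n$ the last difference is at most $1$. It remains to choose any $z^0\in\Sigma$ and to put $V_0=V(z^0)$ and $g(t)=F_t(z^0)$.
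\end{proof}

\subsection{The lacunary example}

Here no logarithm may be lost, so we use a single constraint and compute directly. We need the Berry--Esseen theorem~\cite[Section XVI.5]{Feller} in the following form: if $S$ is a sum of $m$ independent centered random variables, each bounded in absolute value by $m^{-1/2}$, and $\operatorname{Var}S\ge\frac14$, then the distribution function of $S$ differs uniformly by $O(m^{-1/2})$ from that of the centered Gaussian with the same variance.

\begin{lemma}\label{lem:growth}
There is a universal constant $c>0$ with the following property. For every sufficiently large integer $N$ there are a body of dimension less than $2^{41N}$ and an environment such that
$$
\PP\left(D_r\ge c\,2^{-N}r\right)\gtrsim\frac{2^N}r\qquad\text{for all }r\in R_N\eqdef\left\{2^{N+1},2^{N+2},\ldots,2^{2N}\right\}.
$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lacunary} assuming Lemma~\ref{lem:growth}]
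Take the product of the body in Lemma~\ref{lem:growth} with $[-1,1]$. On the new coordinate use an independent environment, equal to $2L$ times the counting measure of $U+2L\Z$, where $L=2^{2N}$ and $U$ is uniformly distributed on $[-L,L]$. For $r\in R_N$ the events $G_r=\{r/2<|U|\le r\}$ are disjoint, $\PP(G_r)=r/(2L)$, and on $G_r$ the density ratio of the new factor is at least $L/r$.

Hence the density ratio $\overline D_r$ of the product satisfies
$$
\PP\left(G_r\cap\left\{\overline D_r\ge c\,2^N\right\}\right)\gtrsim\frac rL\cdot\frac{2^N}r=2^{-N}.
$$
We sum over the $N$ radii in $R_N$ and apply Lemma~\ref{lem:transfer} with $\lambda=c\,2^{N-1}$. This shows that the weak $(1,1)$ norm of $M_{R_N}$ is $\gtrsim N$, in a dimension that is at most $2^{41N}$. Choose $N=\lfloor\frac1{41}\log_2n\rfloor$ and use~\eqref{eq:pad}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
We first treat a log-concave density in place of a body. Put
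$$
\eta=2^{-N},\qquad\omega=2^{2N},\qquad m=2^{10N},
$$
and for $z\in\R^m$ define
$$
\varphi(z)\eqdef\frac1{\sqrt m}\sum_{i=1}^m\cos z_i,\qquad\Phi(z)\eqdef\frac{|z|^2}2+\frac{|\varphi(\omega z)|}\eta.
$$
The Hessian of $\varphi(\omega z)/\eta$ has norm at most $\omega^2/(\eta\sqrt m)=1$. So $\Phi$ is the maximum of two even convex functions. Let $\gamma$ be the standard Gaussian density on $\R^m$, and let
$$
u(z)\eqdef\frac1{\mathcal Z}\gamma(z)e^{-|\varphi(\omega z)|/\eta}
$$
be the probability density proportional to $e^{-\Phi}$.

If $G$ has density $\gamma$ and $r\ge2^N$, then the density of $rG$ modulo $2\pi$ is a product of $m$ factors of the form $1+O(e^{-r^2/2})$. For large $N$ it therefore lies between $\frac12$ and $2$. Let $\Theta$ be uniformly distributed on $\T^m$. Using the last remark with $r=\omega$, and then the Berry--Esseen theorem with error $m^{-1/2}=\eta^5$, we get
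\begin{equation}\label{eq:Z}
\mathcal Z\asymp\E\left[e^{-|\varphi(\Theta)|/\eta}\right]=\int_0^\infty e^{-x}\,\PP\left(|\varphi(\Theta)|\le\eta x\right)dx\asymp\eta.
\end{equation}

Define the environment
$$
\nu_0\eqdef\frac{(2\pi)^m}{2^m}\sum_{\epsilon\in\{-1,1\}^m}\ \sum_{l\in\Z^m}\delta_{\Theta+\eta\epsilon+2\pi l}.
$$
Fix $r\in R_N$. Then $k=\omega/r$ is a positive integer, and $\sigma\eqdef k\eta=2^N/r$ lies in $[\eta,\frac12]$. The variable $\Theta'=k\Theta$ is again uniformly distributed on $\T^m$. At the point $x=\Theta+\eta\epsilon+2\pi l$ we have $\varphi(\omega x/r)=\varphi(\Theta'+\sigma\epsilon)$, whatever the value of $l$. So we can sum the Gaussian factor over $l$ and use~\eqref{eq:Z} to obtain
\begin{equation}\label{eq:Dtilde}
\widetilde D_r\eqdef\int r^{-m}u(x/r)\,d\nu_0(x)\gtrsim\frac1\eta\,\PP_\epsilon\left(|\varphi(\Theta'+\sigma\epsilon)|\le\eta\right),
\end{equation}
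where $\PP_\epsilon$ refers to a uniformly random choice of signs.

Consider the event
$$
\mathscr E\eqdef\left\{|\varphi(\Theta')|\le\sigma\quad\text{and}\quad\frac1m\sum_{i=1}^m\sin^2\Theta_i'\ge\frac14\right\}.
$$
By the Berry--Esseen theorem and Chebyshev's inequality, $\PP(\mathscr E)\gtrsim\sigma$. We have
$$
\varphi(\Theta'+\sigma\epsilon)=\varphi(\Theta')\cos\sigma-S\sin\sigma,\qquad\text{where}\quad S=\frac1{\sqrt m}\sum_{i=1}^m\epsilon_i\sin\Theta_i'.
$$
The left side is at most $\eta$ in absolute value whenever $|S-\varphi(\Theta')\cot\sigma|\le\eta/\sigma$. On $\mathscr E$ this confines $S$ to a subinterval of $[-2,2]$ of length $2\eta/\sigma\geq\eta$, and the variance of $S$ under $\PP_\epsilon$ lies in $[\frac14,1]$. By the Berry--Esseen theorem, the probability in~\eqref{eq:Dtilde} is then $\gtrsim\eta/\sigma$. So for a universal $c>0$,
\begin{equation}\label{eq:Dtildelarge}
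\PP\left(\widetilde D_r\ge2c/\sigma\right)\gtrsim\sigma.
\end{equation}

To pass to a body we use the standard approximation of a log-concave density by marginals of convex sets (see, for example,~\cite{AKM}). Let $s=m^4$ and
$$
B\eqdef\left\{(z,w)\in\R^m\times\R^s:\ \|w\|_\infty+\Phi(z)/s\le1\right\}.
$$
Since $\Phi(0)\le m<s$, this is a body, and its dimension is $m+m^4<2^{41N}$. The marginal on $\R^m$ of the uniform distribution on $B$ is the probability density $u'$ proportional to $(1-\Phi/s)_+^s$. For $x\ge0$ we have
$$
0\le e^{-x}-(1-x/s)_+^s\le x^2e^{-x}/s.
$$
Also $u\lesssim\gamma/\eta$ by~\eqref{eq:Z}, and $0\le\Phi(z)\le|z|^2+m$. Hence $\int\Phi^2u\lesssim m^2/\eta\le m^3$, and therefore $\|u-u'\|_{L_1}\lesssim1/m$.

Let $\nu$ be the product of $\nu_0$ and Lebesgue measure on $\R^s$. The density ratio of $B$ is $D_r=\int r^{-m}u'(x/r)\,d\nu_0(x)$, so that
$$
\E\left|D_r-\widetilde D_r\right|\le\|u-u'\|_{L_1}\lesssim\frac1m.
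$$
By Markov's inequality, $\PP(|D_r-\widetilde D_r|>c/\sigma)\lesssim\sigma/m$. For large $N$, this and~\eqref{eq:Dtildelarge} give $\PP(D_r\ge c/\sigma)\gtrsim\sigma$, which is the assertion of the lemma.
\end{proof}

\end{document}
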